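\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\F}{\mathbb F}
\newcommand{\MR}{\mathcal R}
\newcommand{\MS}{\mathcal S}
\newcommand{\MC}{\mathcal C}
\newcommand{\MF}{\mathcal F}
\newcommand{\MX}{\mathcal X}
\newcommand{\sm}{\setminus}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\dof}{dof}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title{Rigidity in Three Dimensions, Symmetric Tensor Matroids, and the Maximality Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Graver conjectured that the generic $d$-dimensional rigidity matroid on $K_n$ is the unique maximal abstract $d$-rigidity matroid. Jackson and Tanigawa verified this for $n\le d+6$. We show that it holds if and only if $d\le 3$ or $n\le d+7$. The main step is a proof that the generic $3$-dimensional rigidity matroid is the $C_2^1$-cofactor matroid. Together with a theorem of Clinch, Jackson and Tanigawa, this gives a combinatorial characterisation of generic rigidity in $3$-space. We also extend the characterisation of the symmetric tensor matroid $\MS_t$ from $t\le5$ to $t\le 6$, which is best possible.
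\end{abstract}

\section{Introduction}
We will compare three linear matroids on the edge set of $K_n$.
\begin{itemize}
\item The {\em rigidity matroid} $\MR_d(K_n)$. Take generic points $x_v\in\mathbb R^d$, and represent $uv$ by the vector with $x_u-x_v$ in position $u$, $x_v-x_u$ in position $v$, and zeros elsewhere.
\item The {\em cofactor matroid} $\MC^{d-2}_{d-1}(K_n)$. Take generic points $x_v\in\mathbb R^2$, and place in positions $u$ and $v$, with opposite signs, the vector of all monomials of degree $d-1$ in the coordinates of $x_u-x_v$.
\item The {\em symmetric tensor matroid} $\MS_t(K_n)$. Take generic vectors $p_v\in\mathbb R^t$, and represent $uv$ by the symmetric product $p_up_v$.
\end{itemize}
The first two are {\em abstract $d$-rigidity matroids}: they have rank $dn-\binom{d+1}2$ and every copy of $K_{d+2}$ is a circuit (see \cite{N} for the equivalence with the original definition). Brakensiek et al.~\cite{BDGGL} showed that $\MS_t(K_n)$ is the dual of $\MR_d(K_n)$ when $t=n-d-1$. The duals of abstract $d$-rigidity matroids are called {\em abstract symmetric $t$-tensor matroids} \cite{JT}.

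Graver \cite{G} conjectured that $\MR_d(K_n)$ is the unique maximal abstract $d$-rigidity matroid in the weak order, and proved this for $d\le2$. The conjecture fails for $d\ge4$ and large $n$, see \cite{GSS,W}. Jackson and Tanigawa \cite{JT} proved it for $n\le d+6$, a range in which $\MR_d(K_n)$ had been described in \cite{J,GGJN}. For $d=3$ the best result concerns the cofactor matroid. Call a sequence of copies of $K_5$ in $K_n$ {\em proper} if each has an edge which is in none of its predecessors.

\begin{theorem}[Clinch, Jackson and Tanigawa \cite{CJT1,CJT2}]\label{thm:CJT}\

(a) $\MC_2^1(K_n)$ is the unique maximal abstract $3$-rigidity matroid on $K_n$.

(b) The rank of an edge set $F$ in $\MC_2^1(K_n)$ is the minimum of $|F\cup C_1\cup\dots\cup C_k|-k$ over all proper sequences $(C_1,\dots,C_k)$.
\end{theorem}

We decide Graver's conjecture for every pair $(n,d)$.

\begin{theorem}\label{thm:main}
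Let $n>d\ge1$. Then $\MR_d(K_n)$ is the unique maximal abstract $d$-rigidity matroid on $K_n$ if and only if $d\le3$ or $n\le d+7$.
\end{theorem}

This follows from two results. The first confirms a conjecture of Whiteley \cite[Conjecture 10.3.2]{W} and solves the characterisation problem for generic rigidity in $3$-space.

\begin{theorem}\label{thm:three}
$\MR_3(K_n)=\MC_2^1(K_n)$ for all $n$. In particular, the formula in Theorem~\ref{thm:CJT}(b) gives the rank function of $\MR_3(K_n)$.
\end{theorem}

To state the second, let $\MC_{n,t}$ consist of the following graphs $F$, with weights $c_t(F)$:
\begin{itemize}
\item $K_n$, with weight $\binom{t+1}2$;
\item $K_s+\bar K_{n-s}$ for $0\le s\le t-1$, with weight $st-\binom s2$;
\item $K_s+(K_{a,b}\,\dot\cup\,\bar K_{n-a-b-s})$ for $s\ge0$, $3\le a,b\le t-s-1$ and $t+2\le a+b+s\le n$, with weight $st-\binom s2+ab-\binom{a+b+s-t}2$.
\end{itemize}
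Each copy of $F\in\MC_{n,t}$ has rank $c_t(F)$ in every abstract symmetric $t$-tensor matroid \cite[Lemmas 2.5, 2.6]{JT}. The main theorem of \cite{JT} says that, for $t\le5$, the closure of every circuit of $\MS_t(K_n)$ is such a copy. It is also shown there that this is false for $t=7$, and the case $t=6$ is left open.

\begin{theorem}\label{thm:six}
Let $1\le t\le6$ and $n\ge t+1$. Every cyclic flat of $\MS_t(K_n)$ is a copy of a graph in $\MC_{n,t}$. Hence $G\subseteq K_n$ is independent in $\MS_t(K_n)$ if and only if each copy of each $F\in\MC_{n,t}$ contains at most $c_t(F)$ edges of $G$.
\end{theorem}

As in \cite{CJT1}, the difficulty in Theorem~\ref{thm:three} lies with vertices of degree five. The spaces of motions of five points which obstruct the addition of such a vertex were studied by Cruickshank \cite{Cr}, and Lemma~\ref{lem:five} is a version of his analysis. Heaton and Winter \cite{HW} recently advocated an algebraic approach to this step. Our use of derivations is an infinitesimal form of the genericity arguments for stress matrices in \cite{Co,GHT}. The main new step is to move degree five vertices around a minimal counterexample until almost all of them lie in implied copies of $K_{5,4}$, and then to obtain a contradiction by counting degrees. Analogous maximality statements for hyperconnectivity and birigidity matroids are false \cite{BT,Ty}.

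\subsubsection*{Example}
The graph $K_{5,4}$ has one non-trivial infinitesimal motion in $3$-space, which comes from the quadric through its nine vertices \cite{BR}. This motion is an affine map on the side $A$ of size five. We will show that this is the only way in which a graph can force five vertices to move affinely but not rigidly: they must have four common neighbours in its closure.

\subsubsection*{Notation and Terminology}
We identify graphs with their edge sets when convenient. We write $N(v)$ and $d(v)$ for the neighbourhood and degree of $v$, $K(A)$ for the set of pairs in $A$, and $K(X,A)$ for the set of pairs between $X$ and $A$. The join of two graphs is denoted by $+$, as is the addition of a vertex or of edges. A set in a matroid is {\em cyclic} if it is a union of circuits, and its {\em nullity} is its size minus its rank.

\section{Motions and Stresses in Three Dimensions}
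\subsection{Homogeneous coordinates}
Let $\F$ be the field of rational functions over $\mathbb C$ in the coordinates of vectors $p_v\in\F^4$, one for each vertex under consideration. We often use genericity in the following form: an algebraic relation between $p_u$ and objects which do not involve $p_u$ is an identity in $p_u$.

A {\em quasi-motion} $q$ assigns a covector $q_v\in(\F^4)^*$ to each vertex $v\in V$. For $c\in\F^V$ put $p(c)=\sum c_vp_v$ and $q(c)=\sum c_vq_v$. Identify vertices with unit vectors, and define linear functionals of $q$ by
\[
[c,c'](q)=q(c)\bigl(p(c')\bigr)+q(c')\bigl(p(c)\bigr).
\]
We call $q$ a {\em motion} if $[v,v](q)=0$ for all $v$. Unless stated otherwise, functionals are restricted to motions. Scaling to $p_v=(1,x_v)$ and writing $q_v=(-\dot x_v\cdot x_v,\dot x_v)$ gives $[u,v]=-(x_u-x_v)\cdot(\dot x_u-\dot x_v)$. So the functionals $[u,v]$ represent $\MR_3$, and matroid terms in Sections 2 and 3 refer to $\MR_3$. A circuit on $n$ vertices has minimum degree at least four and at most $3n-5$ edges.

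For a graph $H$, let $\spn H$ be the span of its edge functionals. Members of $\spn H$ are {\em implied} by $H$, and motions which they all kill are {\em flexes} of $H$. Congruences modulo $H$ are taken modulo $\spn H$. For a space $\MF$ of motions, $\dof_\MF(A)$ is the dimension of $\spn{K(A)}$ restricted to $\MF$. We write $\dof_H(A)$ when $\MF$ is the space of flexes of $H$, and call $A$ {\em rigid} if this is zero. A vertex $x$, possibly in $A$, is an {\em apex} of $A$ if $[x,a]$ is implied for all $a\in A$.

For a $5$-set $A$, let $\lambda^A\in\F^A$ be the solution of $p(\lambda^A)=0$, scaled to have an entry equal to $1$. All its entries are non-zero. The functionals $[\lambda^A,c]=q(\lambda^A)(p(c))$, $c\in\F^V$, form a subspace $\Phi_A$ of $\spn{K(A)}$. We say that $q$ is {\em affine} on a set $A$ if there is a linear map $M$ with $q_a=Mp_a$ for all $a\in A$. For $|A|=5$ this means that $\Phi_A$ kills $q$. A set is affine in $H$ if every flex of $H$ is affine on it.

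Put $y_v=(p_v,q_v)$. Then $[u,v](q)=y_u\cdot y_v$ for a fixed non-degenerate symmetric form on an $8$-dimensional space. Suppose that $q$ is affine on $A$, $|A|\ge4$, and put
\[
S(h,h')=(Mh)(h')+(Mh')(h),\qquad \sigma(h)=(h,-M^{\top}h).
\]
The vectors $y_a$, $a\in A$, span a $4$-dimensional space whose orthogonal complement is $\sigma(\F^4)$, and
\[
y_a\cdot y_{a'}=S(p_a,p_{a'}),\qquad \sigma(h)\cdot\sigma(h')=-S(h,h').
\]
In particular, an affine set with a rigid $4$-subset is rigid.

\begin{lemma}\label{lem:apex}
Let $|A|\ge5$ and $|X|=4$, and suppose that $[x,a]$ vanishes on a space $\MF$ of motions for all $x\in X$, $a\in A$. Then these motions are affine on $A$ and $\dof_\MF(A)\le1$. If $|A|\ge6$ or $A\cap X\ne\emptyset$ then $\dof_\MF(A)=0$.
\end{lemma}
\begin{proof}
The $y_a$ lie in the $4$-dimensional space orthogonal to the $y_x$, so each motion is affine on $A$, and $y_x=\sigma(p_x)$. Hence the quadric $S$ passes through the points of $A\cup X$ and is singular at those of $A\cap X$. Nine generic points lie on one quadric and ten lie on none. If $s=|A\cap X|\ge1$, then $S$ is a form in $4-s$ variables which vanishes at $9-2s\ge\binom{5-s}2$ generic points, so $S=0$.
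\end{proof}

\subsection{Stresses}
A {\em stress} of $H$ is a symmetric matrix $\Sigma$, supported on the edges of $H$ and the diagonal, with $\sum_u\Sigma_{uv}p_u=0$ for all $v$. The off-diagonal parts of stresses are exactly the linear relations between the edge functionals. The stress of $K(A)$, $|A|=5$, is $\lambda^A(\lambda^A)^\top$. For $\xi\in\F^V$ and $h\in\F^4$, let $\partial_{\xi,h}$ be the derivation of $\F$ which sends $p_v$ to $\xi_vh$ for each $v\in V$.

\begin{lemma}\label{lem:stress}
Let $\Sigma$ be a stress and $A$ be a $5$-set.

(a) If a quasi-motion satisfies $[u,v]=0$ whenever $\Sigma_{uv}\ne0$ (including $u=v$), then $\sum_u\Sigma_{uv}y_u=0$ for all $v$.

(b) If $\Sigma\xi=0$, then $\partial_{\xi,h}\Sigma$ is a stress.

(c) If $\lambda^A\cdot\xi=0$, then $\partial_{\xi,h}\lambda^A=0$. Otherwise $\lambda^A$ and the vectors $\partial_{\xi,h}\lambda^A$, $h\in\F^4$, span $\F^A$.
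\end{lemma}
\begin{proof}
For any derivation $\partial$, differentiate the equations in (a) and sum them with weights $\Sigma_{uv}$. The terms $(\partial q_u)(p_v)$ cancel since $\Sigma$ is a stress, leaving $\sum_{u,v}\Sigma_{uv}q_u(\partial p_v)=0$. Taking partial derivatives for $\partial$ gives (a). Part (b) follows by differentiating the stress equations, and (c) follows from $p(\partial_{\xi,h}\lambda^A)=-(\lambda^A\cdot\xi)h$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Suppose that the stresses of $F$ are spanned by those of the copies of $K_5$ in $F$, and that $B$ is a $5$-set which is not rigid in $F$. Then some $\xi$ in the kernel of every stress of $F$ has $\lambda^B\cdot\xi\ne0$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ consist of the vertex sets of these copies, and let $\Lambda$ be the span of the $\lambda^A$, $A\in\mathcal A$. It suffices to show that $\lambda^B\notin\Lambda$.

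Lov\'asz \cite{L} proved that, for non-zero subspaces $U_i$ and a generic hyperplane $\Pi$, the dimension of $\sum(U_i\cap\Pi)$ is the minimum of $\sum_P(\dim\sum_{i\in P}U_i-1)$ over all partitions of the indices into parts $P$. Apply this four times to the spaces $\F^A$, $A\in\mathcal A\cup\{B\}$, and the four hyperplanes given by $p(c)=0$, refining the partition each time. We obtain a partition with $\dim(\Lambda+\F\lambda^B)\ge\sum_P(|V_P|-4)$, where $V_P$ is the union of the sets in $P$. Hence $\Lambda+\F\lambda^B$ is the direct sum of the spaces $\{c\in\F^{V_P}:p(c)=0\}$.

If $\lambda^B\in\Lambda$, then the part $P$ containing $B$ also contains a member of $\mathcal A$. Every flex of $F$ has $q(\lambda)=0$ for all $\lambda\in\Lambda$, so $V_P$ is affine. It has a rigid $5$-subset, so $B$ is rigid, a contradiction.
\end{proof}

\subsection{Vertices of degree at most five}
Let $L+u$ be obtained by joining a new vertex $u$ to a set $B\subseteq V(L)$ of size $4$ or $5$. Write $p_u=p(c)$ with $c\in\F^B$. We may regard $c$ as a vector of indeterminates. Given a flex of $L$, the equations $[u,b]=0$, $b\in B$, can be solved for $q_u$ always if $|B|=4$, and exactly when $[\lambda^B,c]=0$ if $|B|=5$. The solution has $[u,u]=-[c,c]$. So a flex of $L$ extends to $L+u$ if and only if it is killed by
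\[
U(c)=\spn{[c,c]}\quad(|B|=4),\qquad U(c)=\spn{[c,c],[\lambda^B,c]}\quad(|B|=5).
\]
If $L$ is independent, then $L+u$ is independent if and only if $U(c)$ has dimension $|B|-3$ modulo $L$. Note that the functionals $[c,c]$, $c\in\F^B$, span $\spn{K(B)}$.

\begin{lemma}\label{lem:five}
Let $|B|=5$ and $\lambda=\lambda^B$. Let $\MF$ be a space of motions, not involving $c$, with $\dof_\MF(B)\ge2$. If $[c,c]$ and $[\lambda,c]$ are linearly dependent on $\MF$, then one of the following holds.

(i) Every motion in $\MF$ is affine on $B$.

(ii) Some $4$-subset $B'$ of $B$ has $\dof_\MF(B')=0$.

(iii) There are a partition $B=T\cup\{a,b\}$ and a linear form $m$ on $\F^B$, with support $\{a,b\}$ and $m(\lambda)\ne0$, such that the quadratic forms $[c,c](q)$, $q\in\MF$, are exactly the products $m\ell$ with $\ell$ supported on $T$ and $\ell(\lambda)=0$.
\end{lemma}
\begin{proof}
Put $\ell_q(c)=[\lambda,c](q)$, so that $\ell_q(\lambda)=0$. If (i) fails, then $[c,c](q)=m(c)\ell_q(c)$ for a rational function $m$ independent of $q$. So the $\ell_q$ span a space of dimension at least two. The denominator of $m$ divides all of them, so $m$ is a non-zero linear form. Differentiating at $c=\lambda$ gives $m(\lambda)=2$. Since $[v,v]=0$, the supports of $m$ and $\ell_q$ are disjoint. Hence the support of $m$ has one or two elements, which gives (ii) or (iii), respectively.
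\end{proof}

\section{The Maximality Conjecture in Dimension Three}
We will prove three statements together. The third is Theorem~\ref{thm:three}.

\begin{theorem}\label{thm:P}
The following hold for every graph $H$.
\begin{description}
\item[(P1)] Every affine $5$-set has four apices.
\item[(P2)] Let $A=\{o,s,s',a,b\}$ be a $5$-set. If $\{o,s,s'\}$ and $\{o,a,b\}$ are rigid and $[\lambda^A,a]$ is implied, then $a$ or $b$ is an apex of $A$.
\item[(P3)] The matroids $\MR_3$ and $\MC_2^1$ agree on $K(V(H))$.
\end{description}
\end{theorem}

The theorem is trivial for at most four vertices. {\em For the rest of this section we fix $n\ge5$ and assume that it holds for all graphs with fewer than $n$ vertices.}

The role of (P2) is to exclude case (iii) of Lemma~\ref{lem:five}. In that case, write $T=\{o,s,s'\}$ in any order. The motions with $[o,a]=0$ are those with $\ell_o=0$. They kill the edges of the triangles $T$ and $\{o,a,b\}$, and they kill $[\lambda,a]$, but they do not all kill $[s,a]$ or $[s,b]$. Hence
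\begin{equation}\label{eq:pin}
\text{these motions are not the flexes of a graph with fewer than $n$ vertices.}
\end{equation}

\begin{proof}[Proof of (P3)]
By Theorem~\ref{thm:CJT}(a), it suffices to show that no circuit $G$ on $n$ vertices is $\MC_2^1$-independent. Such a circuit has at most $3n-6$ edges, so has a vertex $u$ of degree four or five. Put $L=G-u$ and $B=N(u)$. If $|B|=4$ then $B$ is rigid in $L$. If $|B|=5$ and $\dof_L(B)\ge2$, apply Lemma~\ref{lem:five} to the flexes of $L$. Case (i) is excluded by (P1) and Lemma~\ref{lem:apex}, and case (iii) by applying (\ref{eq:pin}) to $L+oa$.

Thus $B$ has a rigid $4$-subset, or $|B|=5$ and $\dof_L(B)\le1$. By induction the same is true in $\MC_2^1$. Joining a new vertex to a clique raises the $\MC_2^1$-rank by at most three, so $G$ is $\MC_2^1$-dependent in both cases.
\end{proof}

\subsection{Two reduction lemmas}
\begin{lemma}\label{lem:transfer}
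Let $L$ be a graph with fewer than $n$ vertices and $B$ be a $5$-set with $\dof_L(B)\ge3$. Suppose that $\Phi_B\equiv\spn\chi\not\equiv0\pmod L$, where $\chi=\sum_{uv\in E_1}f_{uv}[u,v]$ for some $E_1\subseteq K(V(L))$. Let $F$ be the closure of $L\cup E_1$.

(a) If every $f_{uv}$ is killed by $\partial_{\xi,h}$ whenever $\xi$ is in the kernel of all stresses of $F$, then $B$ is rigid in $F$.

(b) If $\chi=[\lambda^A,a]$ for a $5$-set $A$ and some $a\in A$, then $\dof_L(A)\ge\dof_L(B)$.
\end{lemma}
\begin{proof}
(a) Suppose not. By (P3), some proper sequence attains the minimum in Theorem~\ref{thm:CJT}(b) for $F$. The stresses of its members are linearly independent. Hence its members lie in the closed set $F$, and their stresses span the stress space of $F$. Take $\xi$ as in Lemma~\ref{lem:kernel}.

Since $B$ is affine in $F$, it has a set $X$ of four apices by (P1). For $x\in X$ we have $[\lambda^B,x]\in\Phi_B$, so there is a relation
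\[
\sum_{b\in B}\lambda^B_b[x,b]\equiv g\sum_{uv\in E_1}f_{uv}[u,v]\pmod L.
\]
This is a stress of $F$. By Lemma~\ref{lem:stress}(b) we may apply $\partial=\partial_{\xi,h}$ to its coefficients, which gives $\sum_b(\partial\lambda^B_b)[x,b]\equiv(\partial g)\chi$. By Lemma~\ref{lem:stress}(c), every $[x,b]$ is congruent to a multiple of $\chi$. Lemma~\ref{lem:apex}, applied to the flexes of $L$ killed by $\chi$, now gives $\dof_L(B)\le2$, a contradiction.

(b) Take $E_1=K(A)$. Then $\lambda^A(\lambda^A)^\top$ is a stress of $F$, so (a) applies by Lemma~\ref{lem:stress}(c). Hence $\spn{K(B)}\subseteq\spn{L\cup K(A)}$.
\end{proof}

A {\em counterexample} is a pair $(H,A)$, where $H$ is an independent graph on $n$ vertices for which (P1) or (P2) fails at the $5$-set $A$. Let $\MX$ be the space which the hypothesis requires to be implied: $\Phi_A$ for (P1), and the span of $[\lambda^A,a]$ and the six triangle edges for (P2). By induction,
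\begin{equation}\label{eq:min}
\text{no graph $H'$ with fewer than $n$ vertices has }\MX\subseteq\spn{H'}\subseteq\spn H.
\end{equation}

\begin{lemma}\label{lem:reduce}
Let $(H,A)$ be a counterexample and $u\notin A$ be a vertex of degree at most five. Put $L=H-u$ and $B=N(u)$. Then $|B|=5$, $\dof_L(B)\ge3$, and $\MX\equiv\Phi_B\equiv\spn\chi\not\equiv0\pmod L$ for some $\chi\in\MX$. No pair of vertices of $L$ is congruent to a non-zero multiple of $\chi$.
\end{lemma}
\begin{proof}
We work modulo $L$. By (\ref{eq:min}), $\MX\not\equiv0$. So $|B|\ge4$ and $\MX\subseteq U(c)\subseteq\spn{K(B)}$. The second inclusion is strict, by (\ref{eq:min}) for $L\cup K(B)$. So is the first, since otherwise $\MX$, which does not involve $c$, would contain $[c,c]$ for all $c$. Hence $|B|=5$, $\dof_L(B)\ge3$ and $\MX\equiv\spn\chi$. The last assertion is (\ref{eq:min}) for $L+e$.

Apply Lemma~\ref{lem:five} to the flexes of $L$ killed by $\chi$. In case (ii), the last assertion shows that $B'$ is rigid in $L$, so $H$ is dependent. In case (iii), it shows that $L$ implies $K(T)$ and $ab$. Moreover $m_b[o,a]-m_a[o,b]$ is a multiple of $\chi$ for each $o\in T$. If all three multiples were zero, then every flex of $L$ would have $[c,c]=m\ell$ with $\ell$ supported on $T$. Since $[\lambda,\lambda]=0$, this would give $\dof_L(B)\le2$. So one multiple is non-zero, and then $L+oa+ob$ contradicts (\ref{eq:pin}).

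Thus (i) holds and $\Phi_B\subseteq\spn\chi$. Finally $\Phi_B\not\equiv0$, since $H$ is independent.
\end{proof}

\subsection{Two triangles with a common vertex}
\begin{proof}[Proof of (P2)]
Let $(H,A)$ be a counterexample to (P2), and put $\lambda=\lambda^A$. By choosing another base of its closure, we may assume that $H$ contains both triangles. Modulo their edges,
\[
[\lambda,a]\equiv\lambda_s[s,a]+\lambda_{s'}[s',a],\qquad \lambda_a[\lambda,a]+\lambda_b[\lambda,b]\equiv0 .
\]
So the hypothesis is symmetric in $a$ and $b$, and none of $sa,s'a,sb,s'b$ is implied. We will use the following observation twice.
\begin{quote}
$(*)$ Suppose that a graph has a unique stress $\Sigma$ up to scale, and that $\Sigma_{sa}/\Sigma_{s'a}=\lambda_s/\lambda_{s'}$. Then $\lambda\cdot\xi=0$ whenever $\Sigma\xi=0$.
\end{quote}
Indeed, $\partial_{\xi,h}\Sigma$ is a multiple of $\Sigma$ by Lemma~\ref{lem:stress}(b). So $\partial_{\xi,h}(\lambda_s/\lambda_{s'})=0$ for all $h$, and Lemma~\ref{lem:stress}(c) applies.

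By $(*)$, the unique circuit of $H+sa+s'a$ contains all five vertices of $A$. Hence $o$ and $b$ have degree at least four in $H$, and $s$ and $s'$ have degree at least three. By symmetry $d(a)\ge4$. So $\sum_{v\in A}(6-d(v))\le12$. Since $H$ is independent and not rigid, $\sum_v(6-d(v))\ge14$. Thus some $u\notin A$ has degree at most five.

Take $L$ and $B$ as in Lemma~\ref{lem:reduce}, with $\chi=[\lambda,a]$. Lemma~\ref{lem:transfer}(b) gives $\dof_L(A)\ge3$. The two triangles alone leave three degrees of freedom on $A$, so $L'=L+sa+s'a$ is independent, and neither $A$ nor $B$ is rigid in $L'$. Also $L'$ implies $\Phi_B$. Therefore $L'+u$ has a unique stress $\Sigma$, and it comes from the congruence between $[\lambda^B,u]$ and a non-zero multiple of $\chi$ modulo $L$. It has $\Sigma_{uu}=0$ and satisfies the hypothesis of $(*)$.

Each flex of $L'$ extends to a quasi-motion which satisfies the five edge equations at $u$. By Lemma~\ref{lem:stress}(a), its coordinates lie in the kernel of $\Sigma$, so $q(\lambda)=0$ by $(*)$. Thus $A$ is affine in $L'$. But $A-b$ is rigid in $L'$, so $A$ is rigid, a contradiction.
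\end{proof}

\subsection{Affine sets}
We now prove (P1). From here on, a counterexample means a counterexample to (P1), and we suppose that one exists.

\begin{claim}\label{cl:swap}
Let $(H,A)$ be a counterexample and $u\notin A$ have degree five. Then the vertices $x\ne u$ for which $ux$ is implied form an affine set.
\end{claim}
\begin{proof}
The set $N(u)$ is affine by Lemma~\ref{lem:reduce}. If $ux\notin H$ is implied, we can exchange it for another edge $ub$ of its circuit without changing $\spn H$. Lemma~\ref{lem:reduce} then shows that $N(u)-b+x$ is affine. This set shares four vertices with $N(u)$.
\end{proof}

A {\em root} of a circuit $G$ is a vertex $w$ of degree five such that $(G-w,N(w))$ is a counterexample. Let $(H,A)$ be a counterexample and join a new vertex $w$ to $A$. The set $A$ is not rigid, as otherwise its own vertices would be apices. So $H+w$ contains a unique circuit $G$, and its stress comes from $[\lambda^A,w]\in\spn H$. As $p_w$ is generic, $G-w$ implies $\Phi_A$. By (\ref{eq:min}) it has $n$ vertices, so $w$ is a root of $G$.

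A {\em class} of a circuit is a maximal set of degree five vertices with the same neighbourhood. Choose a circuit $G$ with a root so that it has as few edges as possible and, subject to this, the sum of the squares of its class sizes is as large as possible. Let $\Sigma$ be its stress and $I$ be its set of degree five vertices. Note that $\Sigma_{ww}=0$ at every root $w$, and that
\begin{equation}\label{eq:count}
\sum_{v\in V(G)}(6-d(v))\ge10 .
\end{equation}

\begin{claim}\label{cl:pair}
Let $w$ be a root, and let $u\ne w$ be a non-neighbour of $w$ of degree at most five. Put $A=N(w)$, $B=N(u)$ and $L=G-u-w$.

(a) $|B|=5$, $\dof_L(A)\ge3$, $\dof_L(B)\ge3$, and $\Phi_A\equiv\Phi_B$ has dimension one modulo $L$.

(b) Both $A$ and $B$ are affine and non-rigid in each of $G-u$ and $G-w$.

(c) If a pair of vertices of $L$ is implied by $G-u$ or $G-w$, then it is implied by $L$.

(d) $u$ is a root.
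\end{claim}
\begin{proof}
Part (a) follows from Lemmas~\ref{lem:reduce} and \ref{lem:transfer}(b). Let $\chi$ span $\Phi_A$ modulo $L$. Adding either $u$ or $w$ to $L$ imposes $\chi$ and one further functional $[c,c]$, which gives (b). Modulo $L$ and $\chi$, the functionals $[c,c]$ span a space of dimension at least two. A pair as in (c) does not involve $c$, so it is congruent to a multiple of $\chi$. By Lemma~\ref{lem:reduce} this multiple is zero.

For (d), suppose that $B$ has four apices in $G-u$. Those in $V(L)$ are apices in $L$, by (c). As $B$ is not affine in $L$, the four apices consist of $w$ and a $3$-set $X\subseteq V(L)$. So $L\cup K(w,A)$ implies $L\cup K(w,B)$. These graphs are independent and have the same size, so they have the same span. Renaming $w$ as $u$, we see that $G-w$ implies $K(u,A)$. By Claim~\ref{cl:swap}, $A\cup B$ is affine in $G-w$. Hence the apices $X+u$ of $B$ are apices of $A$ in $G-w$, a contradiction.
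\end{proof}

\begin{claim}\label{cl:five}
$G$ has minimum degree five and $|I|\ge10$. No two vertices of $I$ are adjacent, and all of them are roots.
\end{claim}
\begin{proof}
Let $w$ be a root, $A=N(w)$ and $a\in A$. Put $R=\{x\ne w:\Sigma_{ax}\ne0\}$. We first show that $|R|\ge5$. Take a flex of $G-w$ which does not involve $p_w$, and extend it by $y_w=\sigma(p_w)$. By Lemma~\ref{lem:stress}(a), $\sigma(p_w)$ lies in the span of the $y_x$, $x\in R$. By genericity so does all of $\sigma(\F^4)$. If $|R|\le4$ then the two spaces are equal, and $R$ is a set of four apices of $A$, a contradiction.

So $d(a)\ge5$, and $a$ is not a root. By Claim~\ref{cl:pair}(a) and (\ref{eq:count}), the minimum degree is five and $|I|\ge10$. The set $I'=I\sm(A+w)$ has at least four vertices, and they are roots. Suppose that $a\in A\cap I$. Since $a$ is not a root, Claim~\ref{cl:pair}(d) shows that it is adjacent to all of $I'$. Then $|I'|=4$ and $A\subseteq I$, so $I'$ is a set of four apices of $A$, a contradiction. Thus $A\cap I=\emptyset$ and every vertex of $I$ is a root. The same argument applies to each of them.
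\end{proof}

Claim~\ref{cl:pair} therefore applies to any two vertices of $I$. Call $u\in I$, and its class, {\em full} if $B=N(u)$ has a set $X$ of three apices in $G-u$. In this case, for each $v\in I\sm(X+u)$, the set $X+u$ consists of apices of $B$ in $G-v$, where $B$ is not rigid. So $X\cap B=\emptyset$ by Lemma~\ref{lem:apex}. Every class has at most four vertices, and a class which is not full has at most three.

\begin{claim}\label{cl:full}
At most one class is not full.
\end{claim}
\begin{proof}
Suppose that $u$ and $w$ lie in different non-full classes, and that the class of $w$ is at least as large. Put $A=N(w)$. By Claim~\ref{cl:pair}(b) and (c), $A$ is affine in $G-u$ and has at most two apices there besides $w$. So $(G-u,A)$ is a counterexample. Joining a new vertex to $A$ gives a graph $G'$ which contains a circuit with a root. As $G'$ has as many edges as $G$, this circuit is $G'$ itself. The vertices of $I-u$ keep their neighbourhoods, so $G'$ has a larger sum of squares of class sizes, a contradiction.
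\end{proof}

\begin{claim}\label{cl:six}
Every neighbour of a full vertex has degree at least seven.
\end{claim}
\begin{proof}
Let $u$ be full, with $B$ and $X$ as above, and suppose that $b\in B$ has degree six. Choose $v\in I\sm(X\cup N(b))$. Put
\[
A=N(v),\quad L=G-u-v,\quad B_0=B-b,\quad J=(L-b)\cup K(X,B_0).
\]
By Claim~\ref{cl:pair}(c), $L$ implies $K(X,B)$. The three pairs $K(X,b)$ are independent modulo $J$, and $b$ has degree five in $L$. So there are distinct neighbours $z,z'\notin X$ of $b$ such that $\spn L$ is spanned by $J$, $K(X,b)$, $bz$ and $bz'$.

Write $p_b=p(c)$ with $c\in\F^{B_0}$. Let $\MF_c$ be the space of flexes of $L$ which are affine on $B$. By Claim~\ref{cl:pair}(a), they are affine on $A$, and both $A$ and $B$ have at least two degrees of freedom in $\MF_c$. Since these flexes have $q_b=q(c)$, we can identify $\MF_c$ with the space of flexes of $J$ killed by $[c,z]$, $[c,z']$ and $[c,c]$. Hence $\Phi_A$ lies in the span of these three functionals modulo $J$. Also $\Phi_A\not\equiv0\pmod J$.

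Let $\MF\supseteq\MF_c$ be the space of flexes of $J$ which are affine on $A$. It does not involve $c$. Let $\pi(c)$ and $\pi'(c)$ be the restrictions of $[c,z]$ and $[c,z']$ to $\MF$.

\smallskip\noindent{\em Step 1: $[c,c]$ is not a combination of $\pi(c)$ and $\pi'(c)$ on $\MF$.}
For a flex of $J$, the form $[c,c]$ on $\F^{B_0}\cong\F^4$ lies in the net of quadrics through the seven points of $B_0\cup X$. The flexes in $\MF_c$ give the whole pencil through the generic point $p_b$, so those in $\MF$ give the whole net. Choose three flexes in $\MF$, not involving $c$, which give a basis $S=(S_1,S_2,S_3)$ of the net. Let $\ell$ and $\ell'$ be the corresponding triples of values of $\pi(c)$ and $\pi'(c)$. Their entries are linear forms in $c$.

The net through seven generic points has a finite base locus, so $S_1,S_2,S_3$ is a regular sequence. Its syzygies are therefore generated by the Koszul syzygies, and none is linear. Suppose that $S$ is a combination of $\ell$ and $\ell'$. Then $S\cdot(\ell\times\ell')=0$, so $\ell\times\ell'=k\times S$ for a constant vector $k$. Hence $S\cdot(\ell\times k)=S\cdot(\ell'\times k)=0$, which forces $\ell\times k=\ell'\times k=0$. Whether or not $k=0$, we get $\ell\times\ell'=0$. So $S$ is parallel to a non-zero triple of linear forms. This gives a linear syzygy, a contradiction.

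\smallskip\noindent{\em Step 2: $\pi$ and $\pi'$ are proportional.}
By Step 1, $\Phi_A\subseteq\spn{[c,z],[c,z']}$ modulo $J$. If the linear map $\pi$ had rank at most one, then $\pi(c)$ would span its image. Then $K(X+z,B)$ would vanish on $\MF_c$, contrary to Lemma~\ref{lem:apex}. So $\pi$ has rank at least two, and similarly so has $\pi'$. It follows that $\Phi_A\equiv\spn\chi\pmod J$ has dimension one, and that $\pi'(c)=\beta\pi(c)$ with $\beta\ne0$. The denominator of $\beta$ divides every entry of $\pi(c)$, so $\beta$ does not involve $c$. Thus
\[
[b_i,z']-\beta[b_i,z]\equiv\eta_i\chi\pmod J\qquad(b_i\in B_0),
\]
and the $\eta_i$ are not all zero.

\smallskip\noindent{\em Step 3: a contradiction.}
Let $P$ be the restriction of $\spn{K(A)}$ to $\MF$, so that $\dim P\ge2$. Consider any $i$ with $\eta_i\ne0$. The flexes of $J+b_iz+b_iz'$ are the members of $\MF$ killed by $\pi(b_i)$. By (P1) and Lemma~\ref{lem:apex}, they have at most one degree of freedom on $A$. So $\dim P=2$ and $0\ne\pi(b_i)\in P$.

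On the other hand $\pi(c)\notin P$, since $\pi(c)$ is non-zero, vanishes on $\MF_c$, and $\dof_{\MF_c}(A)\ge2$. So $\pi(b_j)\notin P$ for some $j$, and then $\eta_j=0$. Fix $i$ with $\eta_i\ne0$ and put $E_1=\{b_iz,b_iz',b_jz,b_jz'\}$. Then $A$ is not rigid in $J\cup E_1$.

The relation $[b_j,z']\equiv\beta[b_j,z]\pmod J$ is a stress of $J\cup E_1$, and $[b_j,z]\not\equiv0$. By Lemma~\ref{lem:stress}(b), $\partial_{\xi,h}\beta=0$ for every $\xi$ in its kernel. This contradicts Lemma~\ref{lem:transfer}(a), applied to $J$, the set $A$ and the functional $[b_i,z']-\beta[b_i,z]$.
\end{proof}

\begin{claim}\label{cl:seven}
A vertex of degree seven has at most five full neighbours.
\end{claim}
\begin{proof}
Suppose that $b$ has degree seven and at least six full neighbours. Let $u$ be one of them, with $B$ and $X$ as above, and let $x\in X$. By Claim~\ref{cl:pair}(c), if a pair in $K(x,B)$ is not an edge of $G$, then the circuit which it forms with $G-u$ avoids $I-x$. For the pair $xb$, this circuit would have degree at most two at $b$. So $x\in N(b)$.

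If $x\in I$, take $v\in I\sm(X+u)$. Claim~\ref{cl:swap} shows that $N(x)\cup B$ is affine in $G-v$. This set has the four apices $X+u$ and is not rigid, so $N(x)=B$ by Lemma~\ref{lem:apex}.

At most one neighbour of $b$ lies outside $I$. It follows that $N(b)$ consists of two classes $U,U'$ of size three and a vertex $x\notin I$. Their neighbourhoods $B,B'$ do not contain $x$, and $G-I$ implies $K(x,B\cup B')$.

Choose $v\in I\sm(U\cup U')$. Let $\MF$ be the space of quasi-motions of $G-v$ which satisfy all its edge equations, and satisfy $[s,s]=0$ for all $s\notin U\cup U'$. Each is affine on $B$ and on $B'$, because $y_B$ is orthogonal to $y_{U+x}$ and $y_{B'}$ to $y_{U'+x}$. Let $S,\sigma$ and $S',\sigma'$ be the associated forms and maps. Then $S$ lies in the $4$-dimensional space $\mathcal Q$ of quadrics through $B+x$, and $S'$ lies in the analogous space $\mathcal Q'$.

The six omitted equations are linear in $(S,S')$. They are independent on $\MF$, since $G-v$ has no stress. Their solutions include a flex of $G-v$ with $S\ne0$. Hence
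\begin{equation}\label{eq:rank}
\text{the map $\MF\to\mathcal Q\oplus\mathcal Q'$ has rank at least seven.}
\end{equation}

The stress $\Sigma$ has zero diagonal on $I$. The identity $\sum\Sigma_{st}[s,t]=0$ therefore shows that each member of $\MF$ is killed by $[\lambda^{N(v)},v]$, and so extends to satisfy the edge equations at $v$. Applying Lemma~\ref{lem:stress}(a) at $b$ gives
\begin{equation}\label{eq:row}
\sigma(\zeta)+\gamma y_b=\sigma'(\zeta'),
\end{equation}
where $\gamma=\Sigma_{bb}$, $\zeta=\sum_{s\in U}\Sigma_{bs}p_s$ and $\zeta'=-\sum_{s\in U'+x}\Sigma_{bs}p_s$. Neither $\zeta$ nor $\zeta'$ is a multiple of $p_x$. Now $y_x=\sigma(p_x)=\sigma'(p_x)$, and $y_b$ is isotropic and orthogonal to the images of $\sigma$ and $\sigma'$. So
\[
S(\zeta,\zeta)=S'(\zeta',\zeta'),\qquad S(\zeta,p_x)=S'(\zeta',p_x).
\]
By (\ref{eq:rank}), these two equations on $\mathcal Q\oplus\mathcal Q'$ are dependent.

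The base points of $\mathcal Q$ are just the six given points \cite[Theorem 1.4]{H}. At each of them, pairs of planes show that the map $S\mapsto S(p_s,\cdot)$ has rank three. In particular $S(\zeta,p_x)$ is not identically zero on $\mathcal Q$. So for some $\tau$, the points $\zeta+\tau p_x$ and $\zeta'+\tau p_x$ are base points of $\mathcal Q$ and $\mathcal Q'$. They equal $\mu p_a$ and $\mu'p_{a'}$, with $a\in B$, $a'\in B'$ and $\mu\mu'\ne0$.

By (\ref{eq:row}), $\mu p_a+\gamma p_b=\mu'p_{a'}$. Hence $a=a'$, and either $a=b$ or $\gamma=0$. In both cases $\gamma y_b=(\mu'-\mu)y_a$. Since $\sigma(p_a)-y_a=(0,-S(p_a,\cdot))$, equation (\ref{eq:row}) becomes $\mu S(p_a,\cdot)=\mu'S'(p_a,\cdot)$. These are three independent equations, contrary to (\ref{eq:rank}).
\end{proof}

We can now complete the proof. Let each full vertex receive $1/5$ from each of its five neighbours. By Claims~\ref{cl:six} and \ref{cl:seven}, a vertex of degree $k\ge6$ gives away at most $k-6$; for $k\ge8$ this is just $k/5\le k-6$. Hence $\sum_v(6-d(v))$ is at most the number of non-full vertices in $I$. This is at most three by Claim~\ref{cl:full}, which contradicts (\ref{eq:count}). So (P1) holds, and Theorems~\ref{thm:P} and \ref{thm:three} follow.\hfill$\Box$

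\section{Symmetric Tensor Matroids of Dimension at Most Six}
In this section the $p_v$ are generic vectors of length $t$, and $r_t$ is the rank function of $\MS_t$. Let $\mathcal H(F)$ be the space of symmetric bilinear forms $Q$ with $Q(p_u,p_v)=0$ for all $uv\in F$. It has dimension $\binom{t+1}2-r_t(F)$. Contracting the set $E_v$ of all pairs at a vertex $v$ turns $\MS_t(K_n)$ into $\MS_{t-1}(K_{n-1})$.

\subsection{Cyclic flats of maximum degree at most four}
\begin{lemma}\label{lem:four}
Let $n\ge8$. Every non-empty cyclic flat $F$ of $\MS_6(K_n)$ with maximum degree at most four is a copy of $K_{4,4}$.
\end{lemma}
\begin{proof}
Suppose not. Let $\nu\ge1$ be the nullity of $F$. Let $Q$ be a generic member of $\mathcal H(F)$, with rank $r\ge1$ and kernel $W$ of dimension $\kappa=6-r$. Let $x_v$ be the image of $p_v$ modulo $W$. Since $F$ is a flat, its edges are exactly the pairs with $Q(x_u,x_v)=0$. In particular $x_v\ne0$ for all $v$, so $r\ge2$. Components will always mean components with an edge.

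As $F$ is cyclic, there is a relation $\sum_{uv\in F}\omega_{uv}p_up_v=0$ with all $\omega_{uv}\ne0$. Differentiating the equations $Q(p_u,p_v)=0$ and summing them with these weights gives
\begin{equation}\label{eq:local}
\sum_{u\in N(v)}\omega_{uv}x_u=0\qquad\text{for all }v.
\end{equation}
So $\kappa\ge1$, and no vertex has degree one.

Define the {\em cost} $\gamma=rn-\trdeg(x\mid Q)$. We have $\trdeg(p,Q)=6n+21-r_6(F)$, $\trdeg(Q)\le21-\binom{\kappa+1}2$ and $\trdeg(p\mid Q,x)\le\kappa n$. Hence $\gamma\le r_6(F)-\binom{\kappa+1}2$, and so
\begin{equation}\label{eq:cost}
\gamma\le20-\tbinom{\kappa+1}2,\qquad |F|-\gamma\ge\tbinom{\kappa+1}2+\nu .
\end{equation}
Given an ordering of the vertices, $\gamma$ is the sum of the costs $r-\trdeg(x_v\mid Q,\text{earlier vectors})$. The cost of $v$ is at least the rank of its earlier neighbours. It is at least $r-j$ if $x_v$ is spanned by $j$ earlier vectors, and at least one if $x_v$ is isotropic. Costs of components are defined in the same way, and their sum is at most $\gamma$.

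\smallskip\noindent{\em Case 1: $r=2$.}
Here $\gamma\le10$ and $|F|-\gamma\ge11$. Each component is a graph $K_{a,b}$ with $2\le a,b\le4$ and cost at least $a+b-1$, or a graph $K_s$ with $3\le s\le5$ and cost at least $s$. Except for $K_{4,4}$, its number of edges is at most twice its cost. So $K_{4,4}$ is a component, with cost at least $7$. The rest of $F$ then has cost three and at most four edges, so $|F|-\gamma\le10$, a contradiction.

\smallskip\noindent{\em Case 2: $r=3$.}
Here $\gamma\le14$ and $|F|-\gamma\ge6+\nu$. We claim that a component $D\ne K_{4,4}$ with $e$ edges has cost at least $2e/3$, with equality only if $D=K_{3,4}$.

Suppose first that $D$ has a maximal set $P$ of $s\ge3$ parallel vectors. By (\ref{eq:local}) and the degree bound, every other neighbour of $P$ has neighbourhood $P$. If there are $m$ of these, then $D$ has cost at least $2(s-1)+m$, plus one if $P$ is isotropic. If $P$ is not isotropic, then $e=sm$ with $s,m\le4$. If it is isotropic, then $e=\binom s2+sm$ with $s+m\le5$. The claim follows in both cases.

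Otherwise, order $D$ at random. Of the neighbours of a vertex, any three have rank two, and a random pair has expected rank at least $5/3$ if the degree exceeds two. So the expected rank of the earlier neighbours is at least $2/3$, $7/6$ or $4/3$ for degree $2$, $3$ or $4$, respectively. Each value is at least a third of the degree. Equality at a vertex requires a parallel pair in $D$. But in an ordering which starts with that pair, the second vertex has cost two, which exceeds the rank of its earlier neighbours. So the cost of $D$ exceeds $2e/3$.

If $K_{4,4}$ is not a component, then $|F|-\gamma\le\gamma/2\le7$. Equality would make $14$ a sum of costs equal to $8$, so (\ref{eq:cost}) fails. If $K_{4,4}$ is a component, then one of its sides consists of parallel vectors, so its cost is at least $10$. The rest of $F$ has cost at most four, so $|F|-\gamma<6+2$. Since $\nu\ge2$ here, (\ref{eq:cost}) fails again.

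\smallskip\noindent{\em Case 3: $r\ge4$.}
Suppose that $K_{4,4}$ is a component. Then $W$ is the $2$-dimensional intersection of the spans of its sides. For $v$ in another component, the span of $p_{N(v)}$ misses $W$, contrary to (\ref{eq:local}). So $F$ contains no $K_{4,4}$.

Let $\mathcal Z$ be the space of all edge weightings which satisfy (\ref{eq:local}). The Jacobian of the equations $Q(x_u,x_v)=0$ has rank $|F|-\dim\mathcal Z\le\gamma$, so $\dim\mathcal Z\ge\binom{\kappa+1}2+1$. Call a non-isolated vertex $v$ {\em simple} if (\ref{eq:local}) is the only dependency on $x_{N(v)}$. Every member of $\mathcal Z$ is proportional to $\omega$ at a simple vertex. So a component consisting of simple vertices contributes one dimension to $\mathcal Z$.

Put $\delta=rn-\trdeg(x\mid W)$. Then $\delta\le\trdeg W\le r\kappa$. As before, a vector spanned by $j$ earlier ones contributes at least $r-j$ to $\delta$. By (\ref{eq:local}), a neighbourhood $N(v)$ with a vertex not yet used contributes at least $r+1-d(v)$. For an edge $uv$ we can use both $N(u)$ and $N(v)$, since $u\notin N(u)$.

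If $\kappa=1$, then all vertices are simple, so there are at least two components. Each contributes at least four to $\delta\le5$, a contradiction. So $\kappa=2$, $\delta\le8$ and $\dim\mathcal Z\ge4$. A non-simple vertex $v$ has $W\subseteq\spn{p_{N(v)}}$, and $N(v)$ contributes at least four to $\delta$.

Suppose that two non-simple vertices have different neighbourhoods $N$ and $N'$. If $|N\cup N'|\le6$, then $W\subseteq\spn{p_{N\cap N'}}$, which contradicts the full support of (\ref{eq:local}). If $|N\cup N'|=7$, then $|N\cap N'|=1$ and $W$ contains the common vertex, which is also impossible. So $N$ and $N'$ are disjoint $4$-sets, each of rank two in $x$, and they account for all of $\delta$. Any further dependency on at most four vectors would increase $\delta$. Hence every neighbourhood consists of at least three vertices of $N$ or at least three of $N'$. A vertex with such a neighbourhood is orthogonal to all of $N$ or all of $N'$. This gives $F=K(N,N')$, a contradiction.

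So all non-simple vertices have the same neighbourhood, whose vertices are simple. A member of $\mathcal Z$ which vanishes at one non-simple vertex then vanishes on its whole component. This component therefore contributes at most two dimensions, and $F$ has at least three components. As $\delta\le8$, some component $D$ contributes at most two to $\delta$.

Then $D$ is $4$-regular, its vertices are simple, and $V(D)=N(u)\cup N(v)$ for every edge $uv$ of $D$. So $D$ is complete multipartite. Two non-adjacent vertices of $D$ would be orthogonal to the same $3$-dimensional space, so would be parallel and contribute three. Hence $D=K_5$. By (\ref{eq:local}) its vectors span a totally isotropic space, which has dimension at most two. This contradicts the simplicity of its vertices.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:six} and \ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:six}]
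We use induction on $t$. The cases $t=1$ and $n=t+1$ are trivial. Let $F$ be a cyclic flat other than $\emptyset$ and $E(K_n)$. If a vertex $v$ has degree at least $t$, then $E_v\subseteq F$ and $F-v$ is a cyclic flat of $\MS_{t-1}(K_{n-1})$, so we are done by induction.

Suppose that $F$ has maximum degree at most $t-2$. For $t\le5$ this is impossible by \cite[Lemma 2.8, Theorem 3.4]{JT}, since the closure of every circuit has a vertex of degree at least $t-1$. For $t=6$ we apply Lemma~\ref{lem:four}.

So we may assume that the maximum degree is $t-1$, attained at $v$. Put $N=N(v)$ and $d=n-t-1$. The complement of $F$ is a cyclic flat of $\MR_d(K_n)$ in which $v$ has degree $d+1$. Since $1$-extensions preserve independence \cite{W}, the neighbours of $v$ form a clique in that flat. Thus every edge of $F$ meets $N$. If $\ell$ is the linear form vanishing on $p_N$, then $\mathcal H(F)=\mathcal H(F\cup E_v)\oplus\spn{\ell^2}$.

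Let $F'$ be the closure of the cyclic set $F-v$ in $\MS_{t-1}(K_{n-1})$. We see that $F$ consists of the edges of $E_v\cup F'$ which meet $N$. Also, the nullity of $F$ in $\MS_t$ equals that of $F-v$ in $\MS_{t-1}$. By induction $F'$ belongs to $\MC_{n-1,t-1}$. The degree bound shows that $F'$ is not complete, and that its $K_s$ part, with vertex set $S$ say, is disjoint from $N$.

If $F'=K_s+\bar K_{n-1-s}$, then $F=K(S+v,N)$. As $F$ is dependent and has maximum degree $t-1$, it belongs to $\MC_{n,t}$. Otherwise $F'$ has a part $K_{a,b}=K(A,B)$, and $(t-1,s,a,b)$ is one of
\[
(4,0,3,3),\quad(5,1,3,3),\quad(5,0,3,4),\quad(5,0,4,4).
\]
The edges of $K(A,B)$ which meet $N$ form a cyclic spanning subset of $K(A,B)$ in $\MS_{t-1-s}$. In the first three cases $K(A,B)$ is a circuit, so all its edges meet $N$. In the last case it has rank $13$, so at least $14$ of its edges meet $N$. If neither side is contained in $N$, the missing edges form a path of length two. The remaining edges then have nullity one and properly contain the circuit $K_{3,4}$, so they are not cyclic.

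Hence we may assume, swapping the sides if necessary, that $A\subseteq N$. Then $F$ contains $K(A,B\cup S\cup\{v\})$. This graph belongs to $\MC_{n,t}$ and has nullity $\binom{a+b+s+1-t}2$, which is also the nullity of $F-v$ and hence of $F$. Since $F$ is cyclic, it is equal to this graph.

The second assertion follows because the closure of a circuit is a cyclic flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $d\le2$ is due to Graver \cite{G}, and $d=3$ follows from Theorems~\ref{thm:CJT} and \ref{thm:three}. If $n\le d+7$ then $t=n-d-1\le6$, and the case $t=0$ is trivial. By Theorem~\ref{thm:six}, a set which is dependent in $\MS_t(K_n)$ has more than $c_t(F)$ edges in a copy of some $F\in\MC_{n,t}$. It is therefore dependent in every abstract symmetric $t$-tensor matroid. Duality preserves the weak order on matroids of equal rank, so $\MR_d(K_n)$ is the unique maximal abstract $d$-rigidity matroid.

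For the converse we use Whiteley's example \cite[Section 11]{W}. The graph $K_{6,6}$ is dependent in $\MR_4$ and independent in $\MC_3^2$. For both rigidity and cofactor matroids, a graph is independent in dimension $d$ if and only if its cone is independent in dimension $d+1$. So for $d\ge4$ the graph $K_{d-4}+K_{6,6}$, which has $d+8$ vertices, is independent in $\MC^{d-2}_{d-1}$ but not in $\MR_d$.
\end{proof}

Theorem~\ref{thm:main} does not decide whether some other matroid is the unique maximal abstract $d$-rigidity matroid when $d\ge4$ and $n\ge d+8$. Whiteley's conjecture \cite{W} that the cofactor matroid has this property remains open.

\end{document}
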